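\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\tF}{\widetilde F}
\newcommand{\tm}{\widetilde m}
\newcommand{\nn}[2]{\|#1\|_{(#2)}}
\newcommand{\jap}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}

\title{The discrete $\phi^4$ field on a compact three-manifold}
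\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that ferromagnetic $\phi^4$ models on graphs approximating a compact Riemannian three-manifold have a scaling limit, for every coupling constant and every mass, and that the limit does not depend on the graphs. The only hypotheses are an on-diagonal bound for the discrete heat kernels and their convergence in $L^2$. They hold for graphs built on independent uniform points. The limit is non-Gaussian and satisfies the correlation inequalities of the Ising model, the Lee--Yang theorem and a log-Sobolev inequality. The proof combines second-order perturbation theory with the inequality of Ding, Song and Sun.
\end{abstract}

\maketitle

\section{Introduction and main results}

The discrete Gaussian free field (DGFF) is the reference measure of Euclidean lattice field theory. A quartic potential at each vertex turns it into a ferromagnetic spin system, and this is how the inequalities of the Ising model entered the study of continuum fields \cite{GRS,SG}. A curved manifold has no lattice to start from. Cipriani and van Ginkel \cite{CvG} replaced the lattice by a weighted graph on randomly sampled points, and proved that the DGFF of this graph converges to the Gaussian free field of the manifold. That is a statement about the Green's function tested against smooth functions. It leaves open whether such graphs can carry an interacting field, which is sensitive to every scale down to the distance between the points.

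The basic test case is the $\phi^4$ model in dimension three, where two divergent mass counterterms are needed. In flat space its construction goes back to Glimm and Jaffe \cite{GJ}, and its approximation by the cubic lattice was studied in \cite{Park,BFS,HM,GH}. These works use the translation invariance of the lattice. On compact three-manifolds, Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} constructed a $\phi^4_3$ measure from a singular stochastic PDE; see also \cite{Bai,HSi}. Their approximations are not spin systems, and do not provide correlation inequalities. In the physics literature, Brower et al.\ \cite{Bro} proposed to discretize $\phi^4$ theories on manifolds using vertex-dependent counterterms, and tested the proposal numerically. To our knowledge, no graph approximation of $\phi^4_3$ has been shown to converge on a curved manifold.

\medskip\noindent\emph{Contributions of this article.}
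We prove convergence for a large class of graphs, with a limit common to all of them. We require no symmetry, no bound on the degrees, no regularity of the discrete Green's function and no rate of convergence.

Let $M$ be a compact connected Riemannian manifold of dimension three, without boundary. We write $\dd x$ for its normalized volume measure and $p_t(x,y)$ for the kernel of $\e^{t\Delta_M}$ with respect to $\dd x$. A \emph{grid} is a finite partition of $M$ into measurable cells of positive volume, which we call vertices, together with a symmetric weight $c(x,y)\ge0$ that depends only on the cells of $x$ and $y$. Functions on the vertices are identified with functions on $M$ that are constant on cells. The graph laplacian and the Green's operator are
\[
Lf(x):=\int c(x,y)\,(f(x)-f(y))\,\dd y,\qquad G:=(L+1)^{-1}.
\]
Kernels are always taken with respect to $\dd y$. The centered Gaussian law $\gamma$ with covariance $G(x,y)$ is the DGFF with unit mass. Given $\lambda>0$ and $\rho\in L^\infty(M)$, we define the \emph{discrete $\phi^4$ measure}
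\begin{equation}\label{eq:model}
\nu(\dd\phi)\propto \e^{-U(\phi)}\gamma(\dd\phi),\qquad
U(\phi):=\int\Big(\frac\lambda4\phi(x)^4+\frac{a(x)}2\phi(x)^2\Big)\dd x,
\end{equation}
where
\begin{equation}\label{eq:counter}
a(x):=\rho(x)-3\lambda\, G(x,x)+6\lambda^2\int G(x,y)^3\,\dd y .
\end{equation}
The function $\rho$ is the mass parameter. It may have either sign.

\begin{thm}\label{thm:1}
Consider a sequence of grids with laplacians $L_N$, and let $p^N_t$ be the kernel of $\e^{-tL_N}$. Assume the following.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{as:nash} For every $\kappa>0$ there is $C_\kappa$ such that $p^N_t(x,x)\le C_\kappa t^{-3/2-\kappa}$ for all $N$, $x$ and $t\in(0,1]$.
\item\label{as:conv} For every $t>0$, $p_t^N\to p_t$ in $L^2(M\times M)$.
\end{enumerate}
Let $\lambda>0$ and $\rho\in L^\infty(M)$, and let $\phi_N$ have the law \eqref{eq:model} on the $N$-th grid. Then $\phi_N$ converges in law to a random distribution $\phi$ on $M$. The law of $\phi$ depends only on $M$, $\lambda$ and $\rho$, and not on the sequence of grids.
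\end{thm}

On a flat torus, cubic lattices satisfy the assumptions, and \eqref{eq:model} is the classical lattice approximation. So in that case $\phi$ is the usual $\phi^4_3$ field, and the theorem shows that it is also the limit of all other admissible graphs. Our second result provides admissible graphs on every manifold. They are the random graphs of \cite{CvG}, with a bandwidth close to the connectivity scale.

\begin{thm}\label{thm:2}
Let $x_1,x_2,\ldots$ be independent uniform points of $M$, and let $t_N>0$ satisfy
\[
Nt_N^{3/2}/\log N\to\infty,\qquad Nt_N^{3/2}=N^{o(1)}.
\]
Define
\[
L_Nf(x_i):=\sum_{j=1}^N\frac{p_{t_N}(x_i,x_j)}{Nt_N}\,(f(x_i)-f(x_j)),\qquad 1\le i\le N.
\]
Almost surely, one can assign to the points $x_1,\ldots,x_N$ cells of volume $1/N$, whose maximal distance from their points tends to zero, so that Assumptions \ref{as:nash} and \ref{as:conv} hold.
\end{thm}

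Finally, we strengthen the topology and describe the limit. We write $(f,\phi)$ for the action of $\phi$ on a smooth function $f$.

\begin{thm}\label{thm:3}
Under the assumptions of Theorem \ref{thm:1}, $\phi_N\to\phi$ in law in the Sobolev space $H^{-\alpha}(M)$ for every $\alpha>1/2$, and all joint moments of the variables $(f,\phi_N)$ converge. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\log\E\,\e^{(f,\phi)}\le C(1+\|f\|_\infty^{4/3})$, and $\phi$ is not Gaussian.
\item For non-negative test functions, $\phi$ satisfies the Griffiths, GHS and Lebowitz inequalities. If $f\ge0$, all zeros of $z\mapsto\E\,\e^{z(f,\phi)}$ are purely imaginary.
\item $\Ent(\Psi^2)\le C\,\E\|\nabla\Psi\|_{L^2(M)}^2$ for every $\Psi=g((f_1,\phi),\ldots,(f_k,\phi))$ with $g\in C_b^\infty(\R^k)$.
\item The law of $\phi$ is invariant under the isometries of $M$ that preserve $\rho$.
\end{enumerate}
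\end{thm}

\begin{rmk}
We expect that, for a suitable $\rho$, the law of $\phi$ is the measure of \cite{BDFT}. We do not prove this on curved manifolds. The proofs of Theorems \ref{thm:1} and \ref{thm:3} apply without change in dimensions one and two.
\end{rmk}

The proof studies the mean $m_s(h)$ of the field when the squared mass is raised to $s$ and an external field $h$ is applied. It solves a Burgers equation in $(s,h)$, which is a form of the Polchinski equation \cite{Pol,BBD}. Second-order perturbation theory gives an approximate solution with an integrable defect. The difficulty is to show that the equation is stable, including for large fields. Its linearization involves the covariance in the field $h$, and by the inequality of Ding, Song and Sun \cite{DSS} this covariance is at most its value at $h=0$. Hence stability follows from a bound on the zero-field susceptibility. Conversely, the perturbative approximation improves that bound, and a continuity argument closes the loop. Two different grids can then be compared, because their means solve the same equation.

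The use of \cite{DSS} along the Polchinski flow is due to Bauerschmidt and Dagallier \cite{BD}. They proved log-Sobolev inequalities on the cubic lattice, taking the susceptibility bound from the skeleton inequalities of \cite{BFS}. The idea of solving a flow equation approximately and treating the remainder by a backward stochastic equation appears in the work of Gubinelli and Meyer \cite{GM} on the sine-Gordon model; see also \cite{BG,Duch}. What is new here is the use of \cite{DSS} to control that remainder, the resulting derivation of the susceptibility bound, and the comparison of grids. On the flat torus, the quartic tails expressed by (i) were proved by Hairer and Steele \cite{HSt}.

\medskip\noindent\emph{Structure of the paper.}
Section \ref{sec:prelim} contains the kernel estimates and the correlation inequalities, and discusses the assumptions. Theorems \ref{thm:1} and \ref{thm:2} are proved in Subsections \ref{sub:1} and \ref{sub:2}, and Theorem \ref{thm:3} in Section \ref{sec:sob}.

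\medskip\noindent\emph{Notation.}
The norms $\|\cdot\|_q$ and the inner product $(\cdot,\cdot)$ refer to $\dd x$. Gradients, Laplacians and Brownian motions in spaces of functions refer to this inner product. Constants $C$ may depend on $M$, $\lambda$, $\|\rho\|_\infty$ and the numbers $C_\kappa$, but not otherwise on the grid. For $s\ge1$, the notation $X\lesssim s^{\beta+}Y$ means that for every $\varepsilon>0$ there is $C$ with $X\le Cs^{\beta+\varepsilon}Y$. If an $L^q$ norm occurs in such a bound, $q<\infty$ is any exponent that is large enough in terms of $\varepsilon$, and $C$ may depend on $q$.

\section{Preliminaries: definitions and assumptions}\label{sec:prelim}

We fix a grid satisfying Assumption \ref{as:nash} and drop the index $N$, except from $p_t^N$.

\subsection{The Green's functions}
For $s\ge1$ put
\[
G_s:=(L+s)^{-1},\qquad Q_s:=G_s^2=-\partial_sG_s .
\]
These operators have non-negative kernels, and $G_s1=1/s$. Let $G_s^{(k)}$ be the operator with kernel $G_s(x,y)^k$. Define
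\begin{gather*}
K_s(x):=G(x,x)-G_s(x,x),\qquad b_s(x):=\int\big(G(x,y)^3-G_s(x,y)^3\big)\dd y,\\
T_s\psi(x):=\int G_s(x,y)^3\,(\psi(y)-\psi(x))\,\dd y .
\end{gather*}
We measure grid functions in the norm
\[
\nn\psi s:=s^{-1/4}\|\psi\|_\infty+s^{-3/8}\|L^{1/8}\psi\|_2,\qquad \jap\psi s:=1+\nn\psi s .
\]
It decreases with $s$. It is normalized so that a free field smoothed at distance $s^{-1/2}$ has norm of order one.

\begin{lemma}\label{lem:kernel}
The following bounds hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Q_s(x,y)\lesssim s^{-1/2+}$, $\;0\le K_s\lesssim s^{1/2+}$ and $\;0\le b_s\lesssim s^{0+}$. In particular $G_s^{(2)}$ has norm $\lesssim s^{-1/2+}$ on $L^\infty$.
\item $\nn{G_sg}s\lesssim s^{-5/4+}\|g\|_q$ and $\nn{Q_sg}s\lesssim s^{-9/4+}\|g\|_q$. In particular $\|G_sg\|_\infty\lesssim s^{-1+}\|g\|_q$.
\item If $X$ is a centered Gaussian grid function whose covariance operator is at most $sQ_s$, then $\E\nn Xs^k\lesssim s^{0+}$ for every fixed $k$.
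\item $\|T_s\psi\|_q\lesssim s^{1/4+}\nn\psi s$. Let $T_s^\tau$ be defined like $T_s$, with $G_s(x,y)$ replaced by $\int_\tau^\infty\e^{-st}p^N_t(x,y)\dd t$. For fixed $s$ and $q$ we have $\|(T_s-T_s^\tau)\psi\|_q\le o(1)\nn\psi s$ as $\tau\to0$, uniformly in the grid.
\end{enumerate}
\end{lemma}

\begin{proof}
Assumption \ref{as:nash} gives $p_t^N(x,y)\le C_\kappa(t\wedge1)^{-3/2-\kappa}$ for all $x,y,t$. The operator $\e^{-tL}$ is a contraction on every $L^q$, and it maps $L^q$ to $L^\infty$ with norm at most $(\sup p^N_t)^{1/q}$. For fixed $\beta>0$, the formula
\[
(L+s)^{-\beta}=\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}\e^{-st}\e^{-tL}\,\dd t
\]
therefore shows three things. This operator has norm at most $s^{-\beta}$ on $L^q$. It has norm $\lesssim s^{-\beta+}$ from $L^q$ to $L^\infty$. If $\beta>3/2$, its kernel is $\lesssim s^{3/2-\beta+}$.

The last fact gives the bound on $Q_s$. The rest of (a) follows from $\int G_s(x,y)^2\dd y=Q_s(x,x)$ and
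\begin{equation}\label{eq:Kb}
K_s(x)=\int_1^s\!\!\int G_u(x,y)^2\,\dd y\,\dd u,\qquad b_s(x)=3\int_1^s\!\!\int G_u(x,y)^2Q_u(x,y)\,\dd y\,\dd u .
\end{equation}
Since $L^{1/8}(L+s)^{-1/8}$ is a contraction on $L^2$, we also have
\begin{equation}\label{eq:smooth}
\nn{(L+s)^{-1/8}g}s\lesssim s^{-3/8+}\|g\|_q ,
\end{equation}
which implies (b). In (c), the function $g=(L+s)^{1/8}X$ has covariance at most $s(L+s)^{-7/4}$. Its pointwise variance is thus $\lesssim s^{3/4+}$, and \eqref{eq:smooth} gives the claim.

For (d), write $G_s(x,y)^3$ as a triple integral over times. Keep the factor with the smallest time and bound the other two by their suprema. This gives
\begin{equation}\label{eq:cube}
G_s(x,y)^3\le C\int_0^\infty\e^{-st}\,t^{-1-2\kappa}\,p_t^N(x,y)\,\dd t .
\end{equation}
By Jensen's inequality and $1-\e^{-z}\le z^{1/4}$,
\begin{align*}
\Big\|\int p_t^N(\cdot,y)\,|\psi(y)-\psi(\cdot)|\,\dd y\Big\|_q^q
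&\le(2\|\psi\|_\infty)^{q-2}\cdot2\big(\psi,(1-\e^{-tL})\psi\big)\\
&\le C(st)^{1/4}\big(s^{1/4}\nn\psi s\big)^q .
\end{align*}
For $\kappa<1/(8q)$, Minkowski's inequality now yields $\|T_s\psi\|_q\le Cs^{1/4+2\kappa}\nn\psi s$. The difference of the weights in $T_s$ and $T_s^\tau$ obeys \eqref{eq:cube} with the integral restricted to $t<\tau$. This proves the second assertion.
\end{proof}

\subsection{The model in an external field}
For $s\ge1$ and $h\in L^2(M)$ define the probability measure
\[
\nu_{s,h}(\dd\phi):=\frac1{Z_s(h)}\exp\Big(-\frac{s-1}2\|\phi\|_2^2+(h,\phi)\Big)\nu(\dd\phi).
\]
It depends on $h$ only through the cell averages of $h$. Let $m_s(h)=\nabla\log Z_s(h)$ be its mean and $\Sigma_s(h)=Dm_s(h)$ its covariance operator. By symmetry $m_s(0)=0$. The \emph{susceptibility} is
\[
\chi_s:=\sup_x\int\Sigma_s(0)(x,y)\,\dd y .
\]

\begin{prop}[Correlation inequalities]\label{prop:corr}
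\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The moments $\nu_{s,0}(\phi(y_1)\cdots\phi(y_k))$ are non-negative and decrease with $s$.
\item If $h\ge0$, the third joint cumulants of the values of $\phi$ under $\nu_{s,h}$ are non-positive.
\item For every $h$, of any sign, $0\le\Sigma_s(h)(x,y)\le\Sigma_s(0)(x,y)$.
\end{enumerate}
\end{prop}

For finite ferromagnetic Ising models, (a) comes from the Griffiths inequalities, (b) is the GHS inequality, and the lower bound in (c) is the FKG inequality. The upper bound in (c) is the theorem of Ding, Song and Sun \cite{DSS}. The measure $\nu_{s,h}$ has ferromagnetic pair interactions and single-site weights $\exp(-A_v\phi_v^4-B_v\phi_v^2+h_v\phi_v)$ with $A_v>0$. By \cite{SG}, each such spin is a limit of rescaled sums of ferromagnetically coupled Ising spins, and the inequalities pass to the limit. For (c), this step is carried out in \cite{BD}.

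By (c) and the Schur test, $\Sigma_s(h)$ has norm at most $\chi_s$ on $L^\infty$ and on $L^2$. Since it is the Hessian of $\log Z_s$,
\begin{equation}\label{eq:subg}
\nu_{s,h}\big(\e^{(f,\phi-m_s(h))}\big)\le\e^{\chi_s\|f\|_2^2/2}.
\end{equation}
For $h\ge0$, expand $\nu_{s,0}(\phi(x)\e^{(h,\phi)})$ in powers of $h$. By (a) all terms are non-negative, so the sum is at least the linear term. Together with the convexity of $\log Z_s$ this gives
\begin{equation}\label{eq:linear}
\Sigma_s(0)h\le\nu_{s,0}(\e^{(h,\phi)})\,m_s(h),\qquad \nu_{s,0}(\e^{(h,\phi)})\le\e^{(h,m_s(h))}\qquad(h\ge0).
\end{equation}

Let $\cH\subset L^2(M)$ be a finite-dimensional space that contains the grid functions, and let $\Delta_h$ be its Laplacian. On $\cH$ we have $\partial_sZ_s+\frac12\Delta_hZ_s=0$, and hence
\begin{equation}\label{eq:burgers}
\partial_sm_s+\tfrac12\Delta_hm_s+\Sigma_sm_s=0 .
\end{equation}
The associated diffusion is Eldan's stochastic localization \cite{Eld}, in the form given in \cite{EM}. Let $\phi$ have law $\nu$, and let $(W_s)_{s\ge1}$ be an independent Brownian motion in $\cH$ with $W_1=0$. Put $h_s:=(s-1)\phi+W_s$. By Bayes' formula, the law of $\phi$ given $(h_u)_{u\le s}$ is $\nu_{s,h_s}$. By the innovation theorem and \eqref{eq:burgers}, there is a Brownian motion $B$ in the filtration of $h$ such that
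\begin{equation}\label{eq:loc}
\dd h_s=m_s(h_s)\,\dd s+\dd B_s,\qquad \dd\,m_s(h_s)=\Sigma_s(h_s)\,\dd B_s .
\end{equation}

\subsection{Comments on Assumptions \ref{as:nash}--\ref{as:conv}}
Assumption \ref{as:nash} is equivalent to a uniform Nash inequality in every dimension larger than three \cite{CKS}. It therefore persists when the weights are changed by bounded factors. For uniformly elliptic conductances on the cubic lattice, Assumption \ref{as:conv} is a homogenization statement. Whenever it holds, Theorem \ref{thm:1} gives homogenization of the $\phi^4_3$ measure.

Assumption \ref{as:conv} is equivalent to weak convergence of the semigroups together with convergence of their traces. The first condition is the one used for the Gaussian field in \cite{CvG}. The second excludes spurious low eigenvalues with rapidly oscillating eigenvectors. Smooth test functions do not see such modes, but the quartic term couples to them.

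The upper bound on the bandwidth in Theorem \ref{thm:2} has a similar origin. The DGFF of that graph contains a noise of variance of order $Nt_N$ at each vertex, and the quartic term is no longer a small perturbation of this noise when $Nt_N^2$ is large. We have not tried to find the optimal range of $t_N$.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:1}}\label{sub:1}
We first write down an approximation of $m_s$. We then bound its error, assuming a bound on the susceptibility, and use this to prove that bound. The last step compares two grids.

\subsubsection{Second-order perturbation theory}
Let $\zeta_s$ be centered Gaussian with covariance $G_s$. For a grid function $\psi$ put
\[
V_s(\psi):=-\log\E\,\e^{-U(\psi+\zeta_s)},\qquad F_s:=\nabla V_s .
\]
Completing the square shows that, with $\psi=G_sh$,
\begin{equation}\label{eq:mF}
m_s(h)=\psi-G_sF_s(\psi),\qquad \Sigma_s(h)=G_s-G_s\,DF_s(\psi)\,G_s .
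\end{equation}
Let $\cL:=\partial_s+\frac12\Tr(Q_sD^2)$, acting on functions of $(s,\psi)$. Since $\partial_sG_s=-Q_s$, it annihilates every function of the form $\E\,g(\psi+\zeta_s)$. In particular $\cL\e^{-V}=0$, which gives
\begin{equation}\label{eq:pol}
\cL F_s=DF_s\,Q_sF_s .
\end{equation}

Write $\psi_2:=\psi^2-K_s$ and $\psi_3:=\psi^3-3K_s\psi$, and replace $\rho$ by its cell averages. Define
\begin{align}
F_s^\I(\psi)&:=\lambda\psi_3,\notag\\
F_s^\II(\psi)&:=-3\lambda^2\psi_2\,G_s\psi_3-9\lambda^2\psi\,G_s^{(2)}\psi_2-6\lambda^2T_s\psi+(\rho+6\lambda^2b_s)\psi .\label{eq:F2}
\end{align}
Our approximations of $F_s$ and $m_s$ are
\[
\tF_s:=F_s^\I+F_s^\II,\qquad \tm_s(h):=G_sh-G_s\tF_s(G_sh).
\]

\begin{lemma}\label{lem:pert}
We have $\cL\tF_s=D\tF_s\,Q_s\tF_s-J_s$, where $J_s:=DF_s^\I\,Q_sF_s^\II+DF_s^\II\,Q_s\tF_s$. Moreover,
\begin{align*}
\|F_s^\I(\psi)\|_\infty&\lesssim s^{3/4+}\jap\psi s^3, &\|DF_s^\I(\psi)g\|_\infty&\lesssim s^{3/4+}\jap\psi s^2\nn gs,\\
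\|F_s^\II(\psi)\|_q&\lesssim s^{1/4+}\jap\psi s^5, &\|DF_s^\II(\psi)g\|_q&\lesssim s^{1/4+}\jap\psi s^4\nn gs,
\end{align*}
and $\|J_s(\psi)\|_q\lesssim s^{-5/4+}\jap\psi s^9$.
\end{lemma}

\begin{proof}
Up to a constant $U=U^\I+U^\II$, where $U^\I$ is the integral of $\lambda/4$ times the fourth Wick power of $\phi$ with respect to $G$, and
\[
U^\II(\phi):=\frac12\int\Big(\rho(x)+6\lambda^2\int G(x,y)^3\dd y\Big)\phi(x)^2\,\dd x .
\]
Put
\[
V_s^\I(\psi):=\E\,U^\I(\psi+\zeta_s),\qquad V_s^\II(\psi):=\E\,U^\II(\psi+\zeta_s)-\tfrac12\Var U^\I(\psi+\zeta_s).
\]
Then $\cL V^\I=0$ and $\cL V^\II=\frac12\cL(V^\I)^2=\frac12(\nabla V^\I,Q_s\nabla V^\I)$. Expanding in Hermite polynomials of $\zeta_s$ gives $\nabla V_s^\I=F_s^\I$ and, up to a term independent of $\psi$,
\[
\Var U^\I(\psi+\zeta_s)=\lambda^2(\psi_3,G_s\psi_3)+\tfrac92\lambda^2(\psi_2,G_s^{(2)}\psi_2)+6\lambda^2(\psi,G_s^{(3)}\psi).
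\]
Hence $\nabla V_s^\II=F_s^\II$. It follows that $\cL F^\I=0$ and $\cL F^\II=DF^\I Q_sF^\I$, which is the stated identity.

The four bounds follow term by term from Lemma \ref{lem:kernel}(a),(d), using $\|\psi\|_\infty\le s^{1/4}\nn\psi s$ and the fact that $G_s$ has norm $1/s$ on $L^\infty$. By Lemma \ref{lem:kernel}(b), each term of $J_s$ then has exponent at most $\frac34-\frac94+\frac14=-\frac54$.
\end{proof}

\subsubsection{The remainder}
The next estimate holds for every external field.

\begin{prop}\label{prop:rem}
Let $S\ge1$ and $A\ge1$, and suppose that
\begin{equation}\label{eq:hyp}
\chi_s\le s^{-1}+As^{-9/8}\qquad\text{for all }s\ge S .
\end{equation}
Then, with constants that may depend on $A$ but not on $S$,
\[
\|m_S(h)-\tm_S(h)\|_\infty\lesssim S^{-5/4+}\jap{G_Sh}S^{29}\qquad\text{for all }h .
\]
\end{prop}

\begin{proof}
\emph{An auxiliary diffusion.} Let $\theta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $B$ be a Brownian motion in the space of grid functions. For $s\ge S$ solve
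\[
\dd\xi_s=-\theta_s\,Q_s\tF_s(\xi_s)\,\dd s+G_s\,\dd B_s,\qquad \xi_S=G_Sh,\qquad \theta_s:=\theta\big(s^{-1/20}\nn{\xi_s}s\big).
\]
When $\theta_s\ne0$, Lemma \ref{lem:pert} gives $\|\tF_s(\xi_s)\|_q\lesssim s^{9/10+}$. So the drift is $\lesssim s^{-27/20+}$ in $\nn\cdot s$ and $\lesssim s^{-11/10+}$ in $\|\cdot\|_\infty$, and both bounds are integrable. Split the stochastic integral into dyadic time intervals. The part coming from a subinterval of $[u,2u]$ has covariance at most $uQ_u$. By Lemma \ref{lem:kernel}(c) and the monotonicity of the norms,
\begin{equation}\label{eq:ximom}
\E\jap{\xi_s}s^{29}\lesssim s^{0+}\jap{\xi_S}S^{29}.
\end{equation}

\emph{The linear equation.} In what follows, all functions are evaluated at $\xi_s$, and $\Sigma_s$ stands for $\Sigma_s((L+s)\xi_s)$. Put $R_s:=F_s-\tF_s$ and $r_s:=G_sR_s$. By \eqref{eq:mF}, $r_S=\tm_S(h)-m_S(h)$. By It\^o's formula, \eqref{eq:pol} and Lemma \ref{lem:pert}, the drift of $R_s$ is
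\[
DF_s\,Q_sR_s+(1-\theta_s)(DF_s-D\tF_s)\,Q_s\tF_s+J_s .
\]
Now use $\partial_sG_s=-G_s^2$ and $G_s\,DF_s\,G_s=G_s-\Sigma_s$. We obtain
\begin{equation}\label{eq:r}
\dd r_s=(-\Sigma_sr_s+Y_s)\,\dd s+\big(G_s-\Sigma_s-G_s\,D\tF_s\,G_s\big)\dd B_s,
\end{equation}
where
\[
Y_s:=G_sJ_s+(1-\theta_s)\Big[(G_s-\Sigma_s)G_s\tF_s-G_s\,D\tF_s\,Q_s\tF_s\Big].
\]
By Lemmas \ref{lem:kernel}(b) and \ref{lem:pert}, $\|G_sJ_s\|_\infty\lesssim s^{-9/4+}\jap{\xi_s}s^9$. Since $\chi_s\le(1+A)/s$, the square bracket is $\lesssim s^{-5/4+}\jap{\xi_s}s^9$ in $L^\infty$. Also $1-\theta_s\le s^{-1}\jap{\xi_s}s^{20}$. Therefore
\begin{equation}\label{eq:Y}
\|Y_s\|_\infty\lesssim s^{-9/4+}\jap{\xi_s}s^{29}.
\end{equation}

Let $P_s$ solve $\partial_sP_s=P_s\Sigma_s$ with $P_S$ the identity. By Proposition \ref{prop:corr}(c) and \eqref{eq:hyp}, its norm on $L^\infty$ is at most
\[
\exp\int_S^s\chi_u\,\dd u\le\e^{8A}\,s/S ,
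\]
whatever the path of $\xi$. The noise coefficient in \eqref{eq:r} grows at most polynomially in $\xi_s$. Hence, for $T>S$,
\begin{equation}\label{eq:rep}
r_S=\E[P_Tr_T]-\E\int_S^TP_sY_s\,\dd s .
\end{equation}

\emph{The terminal term.} We let $T\to\infty$ on the fixed grid. In this paragraph constants may depend on the grid. We have $\|P_Tr_T\|_\infty\le C\|R_T(\xi_T)\|_\infty$. As $G_T\to0$, both $F_T$ and $\tF_T$ converge locally uniformly to $\nabla U$. They also grow polynomially, uniformly in $T$. For $\tF_T$ this is clear. The vector $F_T(\psi)$ is the mean of $\nabla U(\psi+\zeta_T)$ under the law of $\zeta_T$ tilted by $\e^{-U(\psi+\zeta_T)}$. Tilting decreases the mean of $U$, and $|\nabla U|\le C(1+U-\min U)$, so $\|F_T(\psi)\|_\infty\le C(1+\|\psi\|_\infty^4)$. Finally, the moments of $\|\xi_T\|_\infty$ are bounded in $T$, because the drift is integrable and $\int_S^\infty Q_s\,\dd s=G_S$. Thus $\E[P_Tr_T]\to0$.

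Combining \eqref{eq:ximom}, \eqref{eq:Y} and \eqref{eq:rep}, we find, for every small $\varepsilon>0$,
\[
\|r_S\|_\infty\le C\jap{\xi_S}S^{29}\int_S^\infty\frac sS\,s^{-9/4+\varepsilon}\,\dd s\le CS^{-5/4+\varepsilon}\jap{\xi_S}S^{29}.\qedhere
\]
\end{proof}

\subsubsection{The susceptibility}
We now remove the hypothesis \eqref{eq:hyp}. Real numbers are identified with constant functions.

\begin{prop}\label{prop:chi}
There are $A$ and $\eta_0$, independent of the grid, such that \eqref{eq:hyp} holds with $S=1$ and
\begin{equation}\label{eq:cuberoot}
m_1(\eta)\le(4\eta/\lambda)^{1/3}\qquad\text{for all constants }\eta\ge\eta_0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Large mass.} Suppose that \eqref{eq:hyp} holds for some $S$ with $A=1$. Take the constant field $h=S^{1/4}$. Then $\psi=G_Sh=S^{-3/4}$ and $\nn\psi S=S^{-1}$. Since $\tF_S(0)=0$, the derivative bounds of Lemma \ref{lem:pert} give $\|\tF_S(\psi)\|_q\lesssim S^{-1/4+}$. By Proposition \ref{prop:rem},
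\begin{equation}\label{eq:smallfield}
\|m_S(S^{1/4})-S^{-3/4}\|_\infty\lesssim S^{-5/4+}.
\end{equation}
In particular $(h,m_S(h))\le CS^{-1/2}$. Now \eqref{eq:linear} yields $\chi_S\le S^{-1}+CS^{-5/4}$. So there is $S_0$, independent of the grid, with the following property: if $S\ge S_0$ and \eqref{eq:hyp} holds with $A=1$, then
\begin{equation}\label{eq:improve}
\chi_S\le S^{-1}+\tfrac12S^{-9/8}.
\end{equation}

On a fixed grid, $DF_s(0)$ converges as $s\to\infty$, so \eqref{eq:mF} gives $\chi_s=s^{-1}+O(s^{-2})$. Hence \eqref{eq:hyp} holds with $A=1$ for some $S$ depending on the grid. Let $S_*$ be the smallest such $S\ge S_0$. If $S_*>S_0$, then \eqref{eq:improve} and the continuity of $\chi_s$ would allow us to decrease it. Therefore $S_*=S_0$.

\emph{Large field.} Let $S\ge S_0$ be large. Put $z:=S^{1/4+1/100}$ and
\[
h_s:=sz+\lambda z^3/4,\qquad 1\le s\le S .
\]
Then $\psi:=G_Sh_S=z+\lambda z^3/(4S)$ satisfies $z\le\psi\le2z$ and $\jap\psi S\le3S^{1/100}$. Since $K_S=o(z^2)$, we have $F_S^\I(\psi)\ge\lambda z^3/2$. By Lemma \ref{lem:pert} and Proposition \ref{prop:rem},
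\[
m_S(h_S)\le\psi-\frac{\lambda z^3}{2S}+CS^{-1/2}\le z ,
\]
where the last step uses $z^3/S\ge S^{-1/4}$. This holds for all $S$ above a threshold that does not depend on the grid.

We carry this bound back to $s=1$ by the GHS differential inequality, familiar from \cite{ABF}. As $h_s\ge0$, Proposition \ref{prop:corr}(b) gives $\Delta_hm_s(h_s)\le0$. By \eqref{eq:burgers}, the function $k_s:=m_s(h_s)-z$ satisfies
\[
\partial_sk_s\ge-\Sigma_s(h_s)k_s .
\]
Let $\partial_sP_s=P_s\Sigma_s(h_s)$ with $P_1$ the identity. Then $P_s$ preserves positivity and $P_sk_s$ is non-decreasing. Hence $k_1\le P_Sk_S\le0$. Since $m_1$ is increasing in the field, $m_1(\lambda z^3/4)\le z$ for all large $z$. This is \eqref{eq:cuberoot}.

\emph{All masses.} Applying \eqref{eq:linear} with $s=1$ and $h=\eta_0$ gives $\chi_1\le C$. By Proposition \ref{prop:corr}(a), $\chi_s\le\chi_1$ for $1\le s\le S_0$. So \eqref{eq:hyp} holds with $S=1$ and a suitable $A$.
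\end{proof}

From now on Proposition \ref{prop:rem} is available for every $S\ge1$, and $\chi_s\le C/s$.

\subsubsection{Comparison of two grids}
Take two grids from the sequence, with indices $N$ and $N'$. Objects attached to the second one carry a prime. Let $\cH$ be the sum of the two spaces of grid functions. Let $h_s$ be the process \eqref{eq:loc} in $\cH$ built from the \emph{first} grid. Put
\[
\psi:=G_Sh_S,\qquad \psi':=G'_Sh_S ,
\]
where the operators act through their kernels. Norms of primed functions are those of the second grid.

\begin{lemma}\label{lem:mom}
For every fixed $k$,
\[
\sup_x\E|m_s(h_s)(x)|^k\lesssim s^{k/4+},\qquad \E\jap\psi S^k+\E\jap{\psi'}S^k\lesssim S^{0+}.
\]
\end{lemma}

\begin{proof}
Let $g\ge0$ with $\|g\|_2=1$, and put $h=\sqrt s\,g$. From $|G_sg(x)|\le Q_s(x,x)^{1/2}$ and the spectral theorem we get $\jap{G_sh}s\lesssim s^{0+}$. Lemma \ref{lem:pert} and Proposition \ref{prop:rem} then give $\|m_s(h)\|_\infty\lesssim s^{1/4+}$. By \eqref{eq:subg}, $\nu_{s,0}(\e^{(h,\phi)})\le C$. So \eqref{eq:linear} shows that $\Sigma_s(0)g\lesssim s^{-1/4+}$. Taking the supremum over $g$ and using Proposition \ref{prop:corr}(c),
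\[
\int\Sigma_s(h)(x,y)^2\,\dd y\lesssim s^{-1/2+}\qquad\text{for all }h\text{ and }x .
\]
By \eqref{eq:loc}, $m_s(h_s)(x)$ is a martingale started at zero whose quadratic variation is $\lesssim s^{1/2+}$. This proves the first bound.

For the second, write $h_S=\int_1^Sm_s(h_s)\,\dd s+B_S$. The $L^q$ norm of the integral is $\lesssim S^{5/4+}$ in every moment. Averaging over the cells of either grid is a contraction on $L^q$. We apply Lemma \ref{lem:kernel}(b) to the integral and Lemma \ref{lem:kernel}(c) to $G_SB_S$ and $G_S'B_S$.
\end{proof}

\begin{lemma}\label{lem:cont}
For fixed $S$, $\;\E\|\tm_S(h_S)-\tm_S'(h_S)\|_2^2\to0$ as $N,N'\to\infty$.
\end{lemma}

\begin{proof}
The norm of $p_t^N$ in $L^2(M\times M)$ is at most $C(t\wedge1)^{-3/4-\kappa}$. By Assumption \ref{as:conv} and dominated convergence, the kernels $G_u$ converge in $L^2(M\times M)$, uniformly in $u\ge1$. So the kernels $G_u^{(2)}$ converge in $L^1(M\times M)$, and the uniformly bounded kernels $Q_u$ converge in $L^2(M\times M)$. By \eqref{eq:Kb}, the uniformly bounded functions $K_S$ and $b_S$ converge in $L^1(M)$. Assumption \ref{as:conv} also shows that every $\e^{t\Delta_M}f$, and hence every $f\in L^2$, is a limit of grid functions. So the cell averages of $\rho$ converge to $\rho$ in $L^2$.

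The covariance operator of $h_S=(S-1)\phi+W_S$ is at most $S^2\chi_1+S$. Therefore
\[
\E\|\psi-\psi'\|_2^2\le(S^2\chi_1+S)\,\|G_S-G_S'\|_{L^2(M\times M)}^2\to0 .
\]
By Lemma \ref{lem:mom}, $\nn\psi S$ and $\nn{\psi'}S$ are bounded in every moment.

Now compare $\tF_S(\psi)$ and $\tF'_S(\psi')$ term by term. Consider first the terms other than $T_S$. The functions in them have tight $L^\infty$ norms and differences tending to zero in $L^1(M)$. The kernels are symmetric, have bounded row integrals, and converge in $L^1(M\times M)$. So the differences of these terms tend to zero in $L^1(M)$, in probability. The same is true of $T_S^\tau\psi-T_S'^{\,\tau}\psi'$ for fixed $\tau>0$, because the truncated Green's kernels are bounded and converge in $L^2(M\times M)$. By Lemma \ref{lem:kernel}(d), it is then true of $T_S\psi-T_S'\psi'$.

Both forces are bounded in $L^q(M)$ in every moment. By interpolation and uniform integrability, $\E\|\tF_S(\psi)-\tF'_S(\psi')\|_2^2\to0$. The lemma follows from the definition of $\tm_S$.
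\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Put $D_s:=m_s(h_s)-m'_s(h_s)$. Both $m$ and $m'$ solve \eqref{eq:burgers} on $\cH$, and $h$ has drift $m$. By It\^o's formula,
\[
\dd D_s=-\Sigma_s'(h_s)D_s\,\dd s+\big(\Sigma_s(h_s)-\Sigma'_s(h_s)\big)\dd B_s .
\]
Fix $s\le2\le S$. For $u\ge s$ let $\partial_uP_u=P_u\Sigma'_u(h_u)$, with $P_s$ the identity. Then $P_uD_u$ is a martingale. By Proposition \ref{prop:chi}, $P_S$ has norm at most $CS$ on $L^2$. Hence
\[
\E\|D_s\|_2^2\le CS^2\,\E\|D_S\|_2^2 .
\]
At time $S$ we decompose
\[
D_S=(m_S-\tm_S)(h_S)+(\tm_S-\tm'_S)(h_S)+(\tm'_S-m'_S)(h_S).
\]
Proposition \ref{prop:rem} and Lemma \ref{lem:mom} bound the first and third terms, and Lemma \ref{lem:cont} handles the second. We obtain
\[
\limsup_{N,N'\to\infty}\ \sup_{1\le s\le2}\E\|D_s\|_2^2\lesssim S^{2-5/2+}=S^{-1/2+}.
\]
Since $S$ is arbitrary, the left side is zero.

The drifts $m$ and $m'$ are Lipschitz. By Girsanov's theorem, the relative entropy of the law of $(h_s)_{s\le2}$ with respect to that of the process \eqref{eq:loc} built from the second grid is $\frac12\int_1^2\E\|D_s\|_2^2\,\dd s$. By Pinsker's inequality, the total variation distance between the laws of $\phi_N+W_2$ and $\phi_{N'}+W_2$ tends to zero. For $f\in L^2(M)$, the characteristic function of $(f,W_2)$ at $1$ is at least $\e^{-\|f\|_2^2/2}$. Dividing by it gives
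\[
\E\,\e^{\mathrm i(f,\phi_N)}-\E\,\e^{\mathrm i(f,\phi_{N'})}\to0 .
\]
So the characteristic functionals converge. The bound $\E(f,\phi_N)^2\le C\|f\|_2^2$ and Weyl's law show that $\E\|\phi_N\|^2_{H^{-\alpha}}$ is bounded for $\alpha>3/2$. The sequence is therefore tight in $H^{-2}(M)$, and it converges in law.

If two sequences of grids satisfy the assumptions, so does the sequence that alternates between them. Hence they have the same limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}\label{sub:2}
We use the following transport estimate \cite[Theorem 2]{GGHS}. For every $\beta>1$, with probability at least $1-CN^{-\beta}$, there is a map $\pi_N:M\to\{x_1,\ldots,x_N\}$ whose fibres have volume $1/N$ and such that
\[
\delta_N:=\sup_xd(x,\pi_Nx)\le C(\log N/N)^{1/3}.
\]
By the Borel--Cantelli lemma, this holds almost surely for all large $N$. We take the fibres as cells, and choose the cells arbitrarily for the finitely many other $N$. Write $t=t_N$. The weights are then $c(x,y)=p_t(\pi_Nx,\pi_Ny)/t$, and the hypotheses give
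\begin{equation}\label{eq:band}
\vartheta:=\delta_N/\sqrt t\to0,\qquad N\le C_\kappa t^{-3/2-\kappa}\quad\text{for every }\kappa>0 .
\end{equation}
The rest of the argument is deterministic. It follows the variational approach to spectral convergence of \cite{BIK,GGHS}.

\subsubsection{Comparison of Dirichlet forms}
The Li--Yau Harnack inequality \cite{LY} states that a positive solution of the heat equation on $M$ satisfies
\[
u(t_1,x)\le u(t_2,y)\,(t_2/t_1)^{C}\exp\Big(\frac{C\,d(x,y)^2}{t_2-t_1}+C(t_2-t_1)\Big),\qquad t_1<t_2 .
\]
Put $t_\pm=(1\pm\vartheta)t$. Applying the inequality once in each variable gives
\[
\e^{-C\vartheta}p_{t_-}(x,y)\le p_t(\pi_Nx,\pi_Ny)\le\e^{C\vartheta}p_{t_+}(x,y).
\]
Let $\Lambda_r:=(1-\e^{r\Delta_M})/r$. For every grid function $u$, the lower bound yields
\begin{equation}\label{eq:lower}
(u,L_Nu)=\frac1{2t}\iint p_t(\pi_Nx,\pi_Ny)(u(x)-u(y))^2\,\dd x\,\dd y\ge(1-o(1))\,(u,\Lambda_{t_-}u).
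\end{equation}
For smooth $f$ put $f_N:=f\circ\pi_N$, so that $\|f_N-f\|_\infty\le C\delta_N$ with $C$ depending on $f$. The upper bound and Minkowski's inequality yield
\begin{equation}\label{eq:upper}
(f_N,L_Nf_N)^{1/2}\le(1+o(1))\,(f,\Lambda_{t_+}f)^{1/2}+C\vartheta\longrightarrow\|\nabla f\|_2 .
\end{equation}

\subsubsection{Assumption \ref{as:nash} holds}
The operators $\Lambda_r$ decrease with $r$. For $t\le r\le1$ and a grid function $u$, \eqref{eq:lower} gives
\[
\|u\|_2^2=r(u,\Lambda_ru)+(u,\e^{r\Delta_M}u)\le2r\,(u,L_Nu)+Cr^{-3/2}\|u\|_1^2 .
\]
For $r<t$, \eqref{eq:band} gives $\|u\|_2^2\le N\|u\|_1^2\le C_\kappa r^{-3/2-\kappa}\|u\|_1^2$. Optimizing over $r\in(0,1]$, we obtain the Nash inequality
\[
\|u\|_2^{2+4/n}\le C\,(u,(L_N+1)u)\,\|u\|_1^{4/n},\qquad n=3+2\kappa ,
\]
uniformly in $N$. By \cite[Theorem 2.1]{CKS}, this implies $p_r^N(x,x)\le Cr^{-n/2}$ for $r\le1$.

\subsubsection{Assumption \ref{as:conv} holds}
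Let $\omega_j^N$ and $\omega_j$ be the ordered eigenvalues of $L_N$ and $-\Delta_M$. Let $u_j^N$ be orthonormal eigenvectors of $L_N$. By \eqref{eq:upper} and the min-max principle, $\limsup_N\omega_j^N\le\omega_j$.

Expand $u_j^N$ in eigenfunctions of $-\Delta_M$. Then \eqref{eq:lower} shows that $(u_j^N)_N$ is precompact in $L^2$. Along a subsequence, $u_j^N\to u_j$ for every $j$. The $u_j$ are orthonormal, and by Fatou's lemma
\[
\|\nabla u_j\|_2^2\le\liminf_N\omega_j^N\le\omega_j .
\]
By induction on $j$ and the variational characterization of $\omega_j$, the function $u_j$ is an eigenfunction with eigenvalue $\omega_j$, and $\omega_j^N\to\omega_j$.

For fixed $r>0$, Assumption \ref{as:nash} gives
\[
\sum_{j>k}\e^{-2r\omega_j^N}\le\e^{-r\omega_k^N}\Tr\e^{-rL_N}\le C(r)\,\e^{-r\omega_k^N}.
\]
So the eigenfunction expansion of $p_r^N$ converges in $L^2(M\times M)$ to that of $p_r$. As the limit does not depend on the subsequence, Theorem \ref{thm:2} follows.\qed

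\section{Convergence in Sobolev spaces and properties of the limit}\label{sec:sob}

We now prove Theorem \ref{thm:3}.

\subsection{Tightness}
Let $(e_j)$ be an orthonormal basis of eigenfunctions of $-\Delta_M$. For dyadic $S\ge1$, let $I_S$ be the set of $j$ with $S\le1+\omega_j<2S$. By Weyl's law, $|I_S|\le CS^{3/2}$. Condition on the process \eqref{eq:loc} up to time $S$. By Lemma \ref{lem:mom} and Proposition \ref{prop:chi},
\[
\sum_{j\in I_S}\E(e_j,\phi_N)^2\le\E\|m_S(h_S)\|_2^2+|I_S|\,\chi_S\lesssim S^{1/2+}.
\]
Thus $\sup_N\E\|\phi_N\|_{H^{-\alpha}}^2<\infty$ for every $\alpha>1/2$. Rellich's theorem gives tightness in each of these spaces, and Theorem \ref{thm:1} identifies the limit. By \eqref{eq:subg}, the moments converge, and the Laplace transforms of the variables $(f,\phi_N)$ converge locally uniformly in the complex plane.

\subsection{Properties of the limit}
\emph{Proof of \textup{(i)}.} Put $\eta=\max(\|f\|_\infty,\eta_0)$. By Proposition \ref{prop:corr}(a), \eqref{eq:linear} and \eqref{eq:cuberoot},
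\[
\E\,\e^{(f,\phi_N)}\le\E\,\e^{(\eta,\phi_N)}\le\exp\big(\eta\,(4\eta/\lambda)^{1/3}\big),
\]
and this passes to the limit. Next, fix a large $S$. By Proposition \ref{prop:corr}(a),(c) and \eqref{eq:smallfield},
\[
\E(1,\phi_N)^2\ge(1,\Sigma_S(0)1)\ge S^{-1/4}\big(1,m_S(S^{1/4})\big)\ge\frac1{2S}.
\]
So $(1,\phi)$ has positive variance, while the logarithm of its Laplace transform grows more slowly than quadratically. It is therefore not Gaussian.

\medskip\noindent\emph{Proof of \textup{(ii)}.} These inequalities and the Lee--Yang theorem hold on every grid \cite{SG}. The inequalities pass to the limit with the moments and Laplace transforms. The location of the zeros is preserved by Hurwitz's theorem.

\medskip\noindent\emph{Proof of \textup{(iii)}.} We follow \cite{BD}, in the formulation of Chen and Eldan \cite{CE}. Fix a grid, and let $\Phi=\Psi^2+\varepsilon$ with $\varepsilon>0$. Write $\nu_s=\nu_{s,h_s}$ and $u(s):=\E\Ent_{\nu_s}(\Phi)$. The martingale $\nu_s(\Phi)$ has differential $(\Cov_{\nu_s}(\Phi,\phi),\dd B_s)$. By \eqref{eq:subg} and the variational formula for the entropy,
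\[
\|\Cov_{\nu_s}(\Phi,\phi)\|_2^2\le2\chi_s\,\nu_s(\Phi)\Ent_{\nu_s}(\Phi).
\]
It\^o's formula therefore gives
\[
u'(s)=-\frac12\,\E\,\frac{\|\Cov_{\nu_s}(\Phi,\phi)\|_2^2}{\nu_s(\Phi)}\ge-\chi_su(s).
\]
By Proposition \ref{prop:chi}, $\Ent_\nu(\Phi)=u(1)\le CS\,u(S)$. The Hessian of the potential of $\nu_{S,h}$ is at least $S-\|a\|_\infty$. For large $S$, the Bakry--\'Emery criterion thus gives
\[
u(S)\le\frac2{S-\|a\|_\infty}\,\nu\big(\|\nabla\Psi\|_2^2\big).
\]
Here we may use the gradient in $L^2(M)$, since the gradient on the grid is its orthogonal projection. Letting $S\to\infty$ and $\varepsilon\to0$ proves the inequality on the grid, with a constant independent of the grid. Both sides converge as $N\to\infty$.

\medskip\noindent\emph{Proof of \textup{(iv)}.} An isometry maps a sequence of grids satisfying Assumptions \ref{as:nash} and \ref{as:conv} to another such sequence. If it preserves $\rho$, it also maps the corresponding measures \eqref{eq:model} to each other. By Theorem \ref{thm:1}, the two sequences have the same limit.\qed

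\end{document}
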